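# Periods are not definable in o-minimal structures of lower arity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Randriambololona constructed a restricted analytic function of $m$ variables that is not definable from restricted analytic functions of $m-1$ variables. We show that an explicit hyperelliptic integral in $m$ variables is not definable, even locally, in *any* o-minimal structure generated by functions of $m-1$ variables. We also show that no Pfaffian closed o-minimal structure is generated by sets of bounded arity, and that an Appell hypergeometric function has infinite analytic complexity.

## 1. Introduction

Structures are expansions of the real field, and definability is with parameters. Fix $m\ge2$. A structure *has arity $\le m$* if it is generated by subsets of $\mathbb R^m$. For o-minimal structures this is the same as being generated by functions of $m-1$ variables, by cell decomposition.

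### Previous results

Randriambololona [R] proved that the structure $\mathbb R_{\mathrm{an}(m-1)}$, generated by restricted analytic functions of $m-1$ variables, defines the same subsets of $\mathbb R^m$ as $\mathbb R_{\rm an}$ but omits some restricted analytic function of $m$ variables. To my knowledge this is the best previous result on arity in o-minimal fields. The function is built by diagonalization, and the proof relies on Gabrielov's model completeness theorem for analytic functions.

For the more restrictive notion of superposition, Hilbert noted that some analytic functions of three variables are not superpositions of analytic functions of two. Ostrowski [O] showed that $\sum x^k/k^y$ is not a superposition of algebraic functions and analytic functions of one variable. Stepanova [St] proved that some solutions of the heat equation have *infinite analytic complexity*: they are not superpositions of addition and analytic functions of one variable. Beloshapka [B] recently characterized the constant-coefficient linear systems with solutions of this kind, in any number of variables. I know of no previous holonomic example. It has been conjectured that every hypergeometric function has finite analytic complexity (see [Kr]).

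### New results

For $x\in(-\infty,1)^m$ define the analytic function
$$\Pi_m(x)=\int_0^1\frac{dt}{\sqrt{t(1-t^m)(1-x_1t)\cdots(1-x_mt)}} .$$

**Theorem A.** *No o-minimal structure of arity $\le m$ defines the restriction of $\Pi_m$ to a nonempty open set.*

The case of $\mathbb R_{\mathrm{an}(m-1)}$ gives the theorem of [R] with an explicit, holonomic witness. Theorem A assumes no analyticity, model completeness or growth bound for the structure. Both hypotheses are sharp. The graph of $\Pi_m$ over a compact box generates an o-minimal structure of arity $\le m+1$, and $(\mathbb R,+,\cdot,\mathbb Z)$ defines every Borel set.

**Corollary B.**

1. *In every o-minimal expansion of $\mathbb R_{\rm an}$, the definable subsets of $\mathbb R^{m+1}$ generate strictly more than those of $\mathbb R^m$.*
2. *No o-minimal structure of bounded arity defines the area functions of all semialgebraic families of plane sets of finite area.*
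3. *No o-minimal structure of bounded arity contains the Pfaffian closure of the real field. In particular, no maximal o-minimal structure has bounded arity.*

These follow from a general criterion. Let $S$ be a smooth irreducible complex variety with an étale map $x:S\to\mathbb A^m$. Consider an integrable system
$$dY=\sum_i A_iY\,dx_i,\qquad A_i\in M_r(\mathcal O(S)).\tag{1}$$
Let $Y$ be a local fundamental matrix and $E=\mathbb C(S)(Y)$. The derivations of $E/\mathbb C(S)$ that commute with all $\partial/\partial x_i$ form the Lie algebra $\mathfrak g$ of the differential Galois group [PS]. Assume:

- **(H1)** $\mathfrak g$ is simple and nonabelian.
- **(H2)** No algebraic curve in $S\times GL_r$ is *horizontal*, that is, tangent to the distribution (1).

Call $f(x)$ an *implicit superposition* if it is a component of a solution $(z_1(x),\dots,z_q(x))$ of $q$ equations with nonzero Jacobian in $z$, of the following kind. Each equation is either polynomial in $(x,z)$, or has the form $w_0=h(w_1,\dots,w_{m-1})$ with the $w_i$ among the variables $x,z$. The functions $h$ are holomorphic in the complex case and $C^\infty$ in the real case. This includes all ordinary superpositions of such functions and arithmetic operations.

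**Theorem C.** *Assume (H1) and (H2), and let $f\in E$ be transcendental over $\mathbb C(x)$.*

*(a) $f$ is not an implicit superposition on any nonempty open subset of $\mathbb C^m$ or $\mathbb R^m$.*

*(b) If $f$ is real-valued on a nonempty open $U\subset\mathbb R^m$, then $f|_U$ is not definable in any o-minimal structure of arity $\le m$.*

**Corollary D.** *Appell's function $F_1(\frac13;\frac13,\frac13;1;x_1,x_2)$ has infinite analytic complexity. Thus the conjecture above is false.*

Algebraic functions are allowed throughout, so these results do not concern resolvent degree.

### Method and credits

The derivatives of a holonomic function generate a field of finite transcendence degree, so counting Taylor coefficients as in [R] gives nothing. Instead, each function of $m-1$ variables defines an ideal in a Lie algebra of symmetries. An iterated commutator of these ideals kills any implicit superposition, but not $f$ (§3). The vanishing survives passage to limits (§4), and every definable function is a limit of implicit ones (§5).

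The symmetry algebra and the Taylor morphism are in the spirit of the Galois theories of Umemura and Malgrange. For related uses of simple Galois groups see [BCFN], and for a related specialization theorem see [CD]. Studying definability through derivations goes back to Ax and Wilkie; see also [FK]. Lemma 4.1 is inspired by Scanlon [Sc], Lemma 5.1 by Wilkie's theorem of the complement [W], and Lemma 5.2 by the Danskin–Clarke calculus of maxima. All three are proved below.

We use basic o-minimality [vdD] and the following facts.

- **(F1)** In an o-minimal structure, each closed definable subset of $\mathbb R^p$ is the zero set of a definable $C^1$ function [DM, Appendix C].
- **(F2)** A finitely generated differential algebra over a differential field of characteristic zero satisfies the ascending chain condition on radical differential ideals (Ritt–Raudenbush) [Ko].
- **(F3)** In characteristic zero, a prime differential ideal $\mathfrak p\subset k\{Z\}$ has the form $[\mathcal A]:Q^\infty$, with $\mathcal A\subset\mathfrak p$ finite and $Q\notin\mathfrak p$. Here $[\mathcal A]$ is the differential ideal generated by $\mathcal A$ [Ko, Ch. IV].

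## 2. Symmetries of differential fields

A *$\Delta$-field* is a field $K\supset\mathbb R(x_1,\dots,x_m)$ with commuting derivations $\partial_i$ extending $\partial/\partial x_i$. Write $C_K$ for its constants and $T_K=\bigoplus K\partial_i$.

A *chart* is a tuple $u\in K^m$ with $\det(\partial_iu_j)\ne0$. An element of $T_K$ is determined by its values on $u$. Hence the elements $\partial^u_i\in T_K$ defined by $\partial^u_iu_j=\delta_{ij}$ commute. Put $K^u=\ker\partial^u_m$, the field of "functions of $u_1,\dots,u_{m-1}$".

A chart is *adapted* to $\xi\in T_K\setminus\{0\}$ if $\xi u_i=0$ for $i<m$. Then $\xi$ is a multiple of $\partial^u_m$, and $K^u=\ker\xi$.

Given a chart $u$, the Taylor map
$$\iota(b)=\sum_\alpha \big((\partial^u)^\alpha b\big)\,X^\alpha/\alpha!$$
makes $\widehat K=\operatorname{Frac}K[[X_1,\dots,X_m]]$ a $\Delta$-extension of $K$, with $\partial_i^u=\partial/\partial X_i$. We record three consequences.

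- **(T1)** Two $\Delta$-extensions of $K$ embed over $K$ in a common one. Indeed, embed them as fields in a field $C$, and map each to $C[[X]]$ by Taylor series.
- **(T2)** In $\widehat K$, each element of $K$ has a $\partial^u_m$-antiderivative. Also, each nonzero $\xi\in T_K$ has an adapted chart there, by straightening a nonsingular formal vector field.
- **(T3)** Let $D_0$ be any derivation of $K$. Applying it to the coefficients of $\iota(b)$ gives a derivation $\widehat D_0:K\to\widehat K$ commuting with the $\partial_i^u$. The constant term of $\widehat D_0b$ is $D_0b$. Moreover $\widehat D_0=\iota D_0$ on any subfield that is stable under the $\partial^u_i$ and on which $D_0$ commutes with them.

A *symmetry* of $K$ is a derivation that kills $x$ and $C_K$ and commutes with all $\partial_i$. Symmetries form a $C_K$-Lie algebra $\mathfrak S(K)$. For any derivation $D$ and chart $u$, put
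$$D^u=D-\sum_i(Du_i)\partial_i^u .$$
This derivation kills $u$ and depends only on $D$ modulo $T_K$. Set
$$\mathfrak I_u(K)=\{D\in\mathfrak S(K): D^u(K^u)=0\}.$$

**Lemma 2.1.** *The map $D\mapsto D^u$ is a Lie algebra isomorphism from $\mathfrak S(K)$ onto the derivations that kill $u$ and $C_K$ and commute with all $\partial^u_i$. The subspace $\mathfrak I_u(K)$ is an ideal.*

*Proof.* A derivation commuting with a basis of $T_K$ normalizes $T_K$. So for symmetries $D,D'$, both $[D^u,\partial_i^u]$ and $[D,D']^u-[D^u,D'^u]$ lie in $T_K$. They kill $u$, so they vanish. The same argument shows that $D\mapsto D^x$ is the inverse map. Finally, $D^u$ preserves $K^u$, and $\mathfrak I_u(K)$ is the kernel of the homomorphism $D\mapsto D^u|_{K^u}$. ∎

**Lemma 2.2.** *Let $L$ be a $\Delta$-field. Suppose given finitely many triples $(K,u,D)$, where $K\subset L$ is a $\Delta$-subfield with chart $u$, and $D:K\to L$ is a derivation that kills $u$ and $C_K$ and commutes with the $\partial_i^u$. Then there is a $\Delta$-extension $L'$ of $L$ such that, for each triple:*

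- *$D$ extends to a derivation of $L'$ that kills $C_{L'}$ and commutes with the $\partial^u_i$;*
- *this extension kills $L'^u$ if $D$ kills $K^u$;*
- *$\partial^u_m$ is surjective on $L'$.*

*Proof.* Take one triple. Let $F=L^u$ if $D$ kills $K^u$, and $F=C_L$ otherwise. By the usual linear disjointness of constants, $K$ and $F$ are linearly disjoint over $K\cap F$. So $D$ extends to $KF$, killing $F$ and commuting with the $\partial_i^u$.

Extend it arbitrarily to a derivation $D_0$ of $L$. By (T3), $\widehat D_0:L\to\widehat L$ extends $D$, kills $F$, and commutes with the $\partial^u_i$. Now replace the triple by $(L,u,\widehat D_0)$ and the ambient field by $\widehat L$. Repeat, treating each triple infinitely often, and take the union. Surjectivity follows from (T2). ∎

**Definition.** A *system* in $K$ is a tuple $(y;\xi_1,\dots,\xi_N)$ with $N\ge1$, $y\in K$ and $\xi_j\in T_K\setminus\{0\}$. Let $K_0$ be the $\Delta$-field generated by $y$ and the coefficients of the $\xi_j$. An *obstruction* consists of a $\Delta$-extension $L$ of $K_0$, charts $u^j$ of $L$ adapted to $\xi_j$, and elements $D_j\in\mathfrak I_{u^j}(L)$ such that
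$$[D_1,[D_2,\dots,[D_{N-1},D_N]\dots]]\,y\ne0.\tag{2}$$

Whether a system is *obstructed* depends only on the system in $K_0$. Applying (T1), and then Lemma 2.2 to the $D_j^{u^j}$, gives:

**Lemma 2.3.** *An obstructed system in $K$ has an obstruction in which $L\supset K$ and each $\xi_j:L\to L$ is surjective.* ∎

In particular, multiplying the $\xi_j$ by nonzero elements of $K$ does not affect whether the system is obstructed.

## 3. The commutator obstruction

A *chain-rule form* is a Kähler differential
$$\theta=db-\sum_{l=1}^{m-1}p_l\,dc_l\in\Omega_{K/\mathbb R}$$
such that $\partial_ib=\sum_lp_l\,\partial_ic_l$ for all $i$. Call $y\in K$ *implicit* if $dy$ is a $K$-linear combination of $dx_1,\dots,dx_m$ and chain-rule forms.

**Proposition 3.1.** *If $y\in K$ is implicit, some system $(y;\xi_1,\dots,\xi_N)$ in $K$ is unobstructed.*

*Proof.* Let $\theta_j=db_j-\sum_l p_{jl}\,dc_{jl}$, for $1\le j\le N$, be the forms used. For each $j$ there are only $m-1$ elements $c_{jl}$, so some nonzero $\xi_j\in T_K$ kills all of them. It then also kills $b_j$.

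Suppose there is an obstruction, with $L\supset K$, and let $D$ be the commutator in (2). By Lemma 2.1, $D$ lies in every $\mathfrak I_{u^j}(L)$. So on $L^{u^j}$, which contains $b_j$ and the $c_{jl}$, the derivation $D$ agrees with an element of $T_L$. Hence $\theta_j(D)=0$ for every $j$. Since $Dx=0$, we get $Dy=0$, a contradiction. ∎

**Proposition 3.2.** *Let $f$ be as in Theorem C, and let $K$ be any $\Delta$-extension of the $\Delta$-field generated by $f$. Then every system $(f;\xi_1,\dots,\xi_N)$ in $K$ is obstructed.*

*Proof.* By (T1) and (T2), there is a $\Delta$-field $L$ containing $K$, $E$, and charts $u^j$ adapted to the $\xi_j$. Fix $j$, and write $u=u^j$ and $F=L^u$.

*Claim: some derivation $D_0$ of $L/F$ has $D_0^xY\ne0$.*

Suppose instead that $D_0Y=\sum(D_0x_i)A_iY$ for all such $D_0$. Then every derivation of $L/F(x)$ kills $Y$, so $Y$ is algebraic over $F(x)$. The extension $F(x)/F$ is transcendental, because $\partial^u_m$ kills $F$ but not every $x_i$. Choose an intermediate field $F'$ with $\operatorname{trdeg}(F(x)/F')=1$.

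Let $p\in S(L)$ be the point given by $\mathbb C(S)\subset L$. The locus of $(p,Y)$ over $F'$ is a curve in $S\times GL_r$, and our assumption says that it is horizontal. By the Nullstellensatz, a horizontal curve then exists over $\mathbb C$. This contradicts (H2) and proves the claim.

Subtracting a multiple of $\partial^u_m$, we may assume $D_0u=0$. By (T3), $\widehat D_0:L\to\widehat L$ kills $u$ and $F$ and commutes with the $\partial_i^u$. Also $\widehat D_0^{\,x}Y\ne0$, since its constant term is $D_0^xY$.

Do this for each $j$ and amalgamate over $L$. Apply Lemma 2.2 to these $N$ derivations, and to a basis of $\mathfrak g=\mathfrak S(E)$ with the chart $x$. We obtain a $\Delta$-field $L'$ such that every element of $\mathfrak g$ extends to a symmetry of $L'$, and each $\mathfrak I_{u^j}(L')$ acts nontrivially on $E$.

Let $C=C_{L'}$. For $D\in\mathfrak S(L')$ the matrix $Y^{-1}DY$ is constant, so $D$ maps $E$ into $E\otimes_{\mathbb C}C\subset L'$. Expanding in a $\mathbb C$-basis of $C$ shows that $D|_E\in\mathfrak g\otimes C$. Since symmetries kill $C$, restriction is a surjective homomorphism of $C$-Lie algebras
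$$\mathfrak S(L')\to\mathfrak g\otimes_{\mathbb C} C .$$
The target is simple by (H1), so each ideal $\mathfrak I_{u^j}(L')$ maps onto it. The target is also perfect, so it is spanned by the images of the commutators in (2).

If all these commutators killed $f$, then $\mathfrak g f=0$. By the Galois correspondence, $f$ would be algebraic over $\mathbb C(S)$, a contradiction. ∎

**Proof of Theorem C(a).** Suppose $f$ is an implicit superposition near $a$. Take Taylor series, and work in $K=\operatorname{Frac}\mathbb C[[x-a]]$. Each equation $w_0=h(w)$ gives a chain-rule form $dw_0-\nabla h(w)\cdot dw$. The linearization of a polynomial equation is a combination of differentials of constants, which are also chain-rule forms. Inverting the Jacobian shows that $f$ is implicit. Propositions 3.1 and 3.2 now give a contradiction. ∎

## 4. Specialization

A *normed $\Delta$-field* is a $\Delta$-field with a nonarchimedean absolute value, trivial on $\mathbb R(x)$, such that $|\partial_ib|\le|b|$ for all $b$ and $i$. Embeddings of normed $\Delta$-fields are isometric.

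The main example is the Hahn field $H(k)=k((t^{\mathbb R}))$ over a $\Delta$-field $k$, with coefficientwise derivations. It is spherically complete.

**Lemma 4.1.** *Any finite subset of a normed $\Delta$-field $K$ lies in a copy of some $H(k)$ inside a normed extension of $K$.*

*Proof. Step 1: amalgamation.* Let $C$ be a nonarchimedean valued field with $\mathbb Q$ trivially valued. On power series over $C$ with bounded coefficients, the supremum norm is multiplicative, being the limit of the Gauss norms of radius $\rho\uparrow1$. The operators $\partial/\partial X_i$ do not increase it.

Two normed extensions of a normed $\Delta$-field can be amalgamated as valued fields in some $C$. Their Taylor maps for the chart $x$ are isometric embeddings into the bounded series over $C$. Passing to the fraction field amalgamates them as normed $\Delta$-fields.

*Step 2: let $k\subset K$ be a trivially valued $\Delta$-subfield, and let $c\in K$ with $|c|\le1$. Then some normed extension of $K$ contains a trivially valued $\Delta$-field $k_1\supset k$ and an element $z\in k_1$ with $|c-z|<1$.*

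We may assume $K$ is complete, with valuation ring $\mathcal O$. The set $\mathfrak p=\{P\in k\{Z\}:|P(c)|<1\}$ is a prime differential ideal. Take $\mathcal A$ and $Q$ as in (F3), and choose $0<\lambda<1$ bounding $|P(c)|$ for $P\in\mathcal A$. Since $|Q(c)|=1$, we have $|P(c)|\le\lambda$ for all $P\in\mathfrak p$.

Thus evaluation at $c$ induces a $k$-algebra homomorphism
$$k_1:=\operatorname{Frac}(k\{Z\}/\mathfrak p)\longrightarrow\mathcal O/\{b:|b|\le\lambda\}.$$
Field extensions in characteristic zero are formally smooth, and $\mathcal O$ is complete. So this map lifts to a $k$-algebra homomorphism $\psi:k_1\to\mathcal O$.

Embed $K$ in the bounded series over $K$ by $\iota$, and embed $k_1$ by $e\mapsto\sum\psi(\partial^\alpha e)X^\alpha/\alpha!$. These differential embeddings agree on $k$. The image of $k_1$ is a field inside the unit ball, so it is trivially valued. The image $z$ of $Z$ satisfies $|\iota(c)-z|\le\lambda$.

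*Step 3: approximation.* By Step 1 we may assume that $K$ contains some $H(k)$. It suffices to enlarge $K$ and this Hahn field so that the latter contains one given $b\in K$.

Suppose $b\notin H(k)$. By spherical completeness there is a nearest point $b_0\in H(k)$. Write $b-b_0=t^\gamma c$ with $|c|=1$, and apply Step 2. If $e_i\in k_1$ are linearly independent over $k$ and $h_i\in H(k)$, then $|\sum e_ih_i|=\max|h_i|$. So the compositum $k_1H(k)$ is isomorphic, as a normed $\Delta$-field, to the corresponding compositum in $H(k_1)$. After amalgamating over it, we have
$$\operatorname{dist}(b,H(k_1))<\operatorname{dist}(b,H(k)).$$

Iterate transfinitely. At limit stages, take unions and amalgamate with $H(\bigcup k_\alpha)$ over $\bigcup H(k_\alpha)$. There is no strictly decreasing $\omega_1$-sequence of real numbers, so eventually $b\in H(k_\alpha)$. ∎

A system is *integral* for a valuation ring $\mathcal O$ if $y$ and all coefficients of the $\xi_j$ lie in $\mathcal O$, and each $\xi_j$ has a coefficient equal to $1$. Such a system can be reduced modulo any prime differential ideal of $\mathcal O$.

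**Lemma 4.2.** *Consider an integral system in a normed $\Delta$-field. If its reduction to the residue field is obstructed, then the system is obstructed.*

*Proof.* By Lemma 4.1 we may assume that the system lies in $H=H(k)$. Its reduction $(\bar y;\bar\xi_j)$ is obtained by taking constant terms. By Lemma 2.3 we may enlarge $k$ so that it carries an obstruction $(\bar u^j,D_j)$, with every $\bar\xi_j$ surjective on $k$.

Extend the $D_j$ coefficientwise to symmetries of $H$. Then (2) holds for $y$, as one sees from the constant term. It remains to find charts $u^j$ adapted to $\xi_j$ with $D_j\in\mathfrak I_{u^j}(H)$. We drop the index $j$.

Write $\xi=\bar\xi+\xi'$, where $\xi'$ has operator norm less than $1$. Choose a $\mathbb Q$-linear right inverse $\sigma$ of $\bar\xi$ on $k$, and extend it coefficientwise. Put $u_m=\bar u_m$ and
$$u_i=(1+\sigma\xi')^{-1}\bar u_i\qquad(i<m).$$
Then $\xi u_i=\bar\xi(1+\sigma\xi')u_i=0$ for $i<m$. Also $w=u-\bar u$ has norm less than $1$. So $u$ is a chart adapted to $\xi$.

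The convergent series
$$\Phi(b)=\sum_\alpha \frac{w^\alpha}{\alpha!}(\partial^{\bar u})^\alpha b$$
defines a ring endomorphism of $H$. It is bijective because $\|\Phi-1\|<1$. For any continuous derivation $\delta$ commuting with the $\partial^{\bar u}_i$, termwise differentiation gives
$$\delta\Phi=\Phi\delta+\sum_i(\delta w_i)\,\Phi\,\partial^{\bar u}_i .$$
Taking $\delta=\partial^{\bar u}_l$ for all $l$ gives $\partial^u_i\Phi=\Phi\partial_i^{\bar u}$. Taking $\delta=D^{\bar u}$ then gives $D^u\Phi=\Phi D^{\bar u}$.

Hence $H^u=\Phi(H^{\bar u})$. Since $D^{\bar u}$ kills $H^{\bar u}=k^{\bar u}((t^{\mathbb R}))$, it follows that $D^u$ kills $H^u$. ∎

**Proposition 4.3.** *Let $K$ be a real closed $\Delta$-field, and let $\mathcal O\supset\mathbb R(x)$ be a valuation ring of $K$ stable under the $\partial_i$. Then its maximal ideal $\mathfrak m$ is differential, and the reduction modulo $\mathfrak m$ of an unobstructed integral system is unobstructed.*

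*Proof.* For $b\in\mathcal O$ and odd $e\geq 1$, write $b=c^e$ with $c\in\mathcal O$. Differentiating gives
$$(\partial_ib)^e\in b^{e-1}\mathcal O.\tag{3}$$
So every prime ideal of $\mathcal O$ is differential. Recall that these primes form a chain.

Call a prime $\mathfrak p$ *good* if the reduced system in $\operatorname{Frac}(\mathcal O/\mathfrak p)$ is unobstructed, and *bad* otherwise. This depends only on $\mathfrak p\cap A$, where $A$ is the differential $\mathbb R(x)$-algebra generated by $y$ and the coefficients of the $\xi_j$. The zero ideal is good. By (F2), choose a good $\mathfrak p_0$ with $\mathfrak p_0\cap A$ as large as possible.

Suppose $\mathfrak m$ is bad. Then the set $\mathcal P$ of primes $\mathfrak p$ with $\mathfrak p\cap A\supsetneq\mathfrak p_0\cap A$ is nonempty, and all its members are bad. We claim that the prime $\mathfrak p_2=\bigcap\mathcal P$ is bad as well.

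To see this, choose an obstruction for each member of $\mathcal P$. Take their ultraproduct along an ultrafilter containing every set $\{\mathfrak p\in\mathcal P:\mathfrak p\subset\mathfrak q\}$, for $\mathfrak q\in\mathcal P$. The map from $A$ to the ultraproduct has kernel $\mathfrak p_2\cap A$. The conditions on the charts and derivations are first order, so we obtain an obstruction modulo $\mathfrak p_2$.

There is therefore an element $b_0\in(A\cap\mathfrak p_2)\setminus\mathfrak p_0$. Let $\mathfrak p_1$ be the largest prime not containing $b_0$. It contains $\mathfrak p_0$ and is not in $\mathcal P$, so it is good. Every strictly larger prime contains $b_0$, so lies in $\mathcal P$ and contains $\mathfrak p_2$.

Thus the localization of $\mathcal O/\mathfrak p_1$ at $\mathfrak p_2$ is a valuation ring of rank one, with residue field $\operatorname{Frac}(\mathcal O/\mathfrak p_2)$. For the associated absolute value, (3) gives $|\partial_ib|^e\le|b|^{e-1}$ on $\mathcal O/\mathfrak p_1$. Letting $e\to\infty$ gives $|\partial_ib|\le|b|$, and this inequality extends to fractions. By Lemma 4.2, $\mathfrak p_2$ is good. This is a contradiction. ∎

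## 5. O-minimal structures of arity $\le m$

Fix an o-minimal structure $\mathcal R$ of arity $\le m$, and let $I=[-1,1]$.

The *min–max families* form the smallest class of definable families $(g_s)$ of continuous functions $\mathbb R^p\to\mathbb R$, for all $p$, such that:

- it contains all definable families of $C^1$ functions of fewer than $m$ variables;
- it is closed under adding dummy variables and permuting variables;
- it is closed under sums and products, taken with independent parameters;
- it is closed under $g_s\mapsto\max_{w\in I}g_s(\cdot,w)$.

This class is also closed under partial minima, under $|g|=\max_{w\in I}wg$, and hence under pointwise maxima and minima.

**Lemma 5.1.** *Let $Q\subset(-1,1)^m$ be a compact box, and let $f:Q\to(-1,1)$ be continuous and definable. Then $f$ is a uniform limit on $Q$ of members of a single min–max family.*

*Proof.* Call a collection of functions on $I^p$ *approximable* if it lies in the uniform closure of a single min–max family. This property is preserved by the operations above and by uniform closure. Call a collection of compact subsets of $I^p$ approximable if it consists of zero sets of an approximable collection of functions.

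Put $d_Z=\min(1,\operatorname{dist}(\cdot,Z))$, using the maximum norm, with $d_\emptyset=1$. If $Z$ is the zero set of $g$, then
$$d_Z(z)=\lim_{\lambda\to\infty}\min\Big(1,\ \min_{w\in I^p}\big(\|z-w\|+\lambda|g(w)|\big)\Big),$$
uniformly by Dini's theorem. So the functions $d_Z$ of an approximable collection are approximable. Consequently, starting from approximable collections, each of the following operations yields an approximable collection:

- pairwise unions, pairwise intersections and coordinate projections;
- closures of increasing unions, and decreasing intersections, since the $d_Z$ converge uniformly;
- forming $Z\cap\{d_{Z'}\ge\eta\}$ for $\eta>0$, and hence forming $\overline{Z\setminus Z'}$.

Let $\mathcal B_p$ be the Boolean algebra of subsets of $I^p$ generated by the definable approximable compact sets. It contains the semialgebraic subsets of $I^p$.

*Claim. Let $(X_\eta)_{\eta>0}$ be a definable, approximable family of compact sets that increases as $\eta\downarrow0$. Then $X=\bigcup X_\eta$ belongs to $\mathcal B_p$.*

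We use induction on $\dim X$, the empty case being trivial. The sets $\overline X$ and
$$B=\bigcap_\eta\overline{\overline X\setminus X_\eta}$$
are definable and approximable, and $\overline X\setminus B\subset X$.

Suppose $\dim B=\dim X$. Since $\dim(\overline X\setminus X)<\dim X$, the set $B\cap X$ has full dimension in $\overline X$. So it contains a nonempty open subset $V$ of $\overline X$. By Baire's theorem, some $X_{1/l}$ contains a nonempty open subset of $V$. That subset is disjoint from $B$, a contradiction.

So $\dim B<\dim X$. By induction, $X\cap B=\bigcup(X_\eta\cap B)$ lies in $\mathcal B_p$. Hence so does $X=(\overline X\setminus B)\cup(X\cap B)$, proving the claim.

Each member of $\mathcal B_{p+1}$ is a finite union of sets $Z\setminus Z'=\bigcup_\eta (Z\cap\{d_{Z'}\ge\eta\})$. So the claim shows that its projection belongs to $\mathcal B_p$.

Next let $h:V\to(-1,1)$ be a definable $C^1$ function, with $V\subset(-1,1)^p$ open and $p<m$. By (F1), choose a definable $C^1$ function $\phi\ge0$ with zero set $\mathbb R^p\setminus V$. The functions $h_\eta=\max(\phi-\eta,0)^2h$, extended by zero, form a definable family of $C^1$ functions on $\mathbb R^p$. The graph of $h$ is the increasing union of the sets
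$$\{(z,w)\in I^{p+1}:\ \phi(z)\ge2\eta,\ (\phi(z)-\eta)^2w=h_\eta(z)\}.$$
These form an approximable family, so the graph belongs to $\mathcal B_{p+1}$.

By $C^1$ cell decomposition, $\mathcal B_m$ therefore contains every definable subset of $(-1,1)^m$. Identify $\mathbb R$ semialgebraically with $(-1,1)$. The members of the $\mathcal B_p$ inside the open cubes then form a structure containing the generators of $\mathcal R$. Hence every definable subset of $(-1,1)^p$ belongs to $\mathcal B_p$, for every $p$.

In particular, the graph $Z$ of $f$ belongs to $\mathcal B_{m+1}$. Closures of members of $\mathcal B_{m+1}$ are approximable, so $Z$ is approximable. Finally,
$$f(z)=\lim_{\lambda\to\infty}\min_{w\in I}\big(w+\lambda d_Z(z,w)\big)$$
uniformly on $Q$, again by Dini's theorem. ∎

**Lemma 5.2.** *Let $\mathcal R\preceq k\preceq K$. Let $\delta$ be a derivation of $K$ such that $\delta(h(c))=\nabla h(c)\cdot\delta c$ for all $k$-definable $C^1$ functions $h:K^p\to K$ with $p<m$ and all $c\in K^p$. Let $g$ be a member of a min–max family, with parameter in $k$. Then for every tuple $z$ in $K$,*
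$$\lim_{(z',\tau)\to(z,0),\ \tau\neq0}\frac{g(z'+\tau\,\delta z)-g(z')}{\tau}=\delta(g(z)),\tag{4}$$
*the limit being taken in $K$. In particular, $\delta z=0$ implies $\delta(g(z))=0$.*

*Proof.* For the initial $C^1$ functions, use the mean value theorem. Property (4) is clearly preserved by sums, products, and adding or permuting variables.

Suppose it holds for $g$, and let $G(z)=\max_{w\in I}g(z,w)$. By curve selection, it suffices to check (4) along definable curves $(z',\tau)\to(z,0)$. Along such a curve, definably choose a maximizer $w'$ for $z'$. It tends to a maximizer $w$ for $z$.

If $w=\pm1$ then $\delta w=0$. So in every case $w'+\tau\delta w\in I$ near the end of the curve. Therefore
$$G(z'+\tau\delta z)-G(z')\ \ge\ g(z'+\tau\delta z,w'+\tau\delta w)-g(z',w')=\tau\,\delta(G(z))+o(\tau).$$
Applying this to the curve $(z'+\tau\delta z,-\tau)$ gives the opposite inequality. ∎

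**Proof of Theorem C(b).** Suppose $\mathcal R$ defines $f|_U$. After translating $x$ and scaling $f$, we may apply Lemma 5.1 on a box $Q$ with nonempty interior on which $f$ is analytic. By definable choice, there are a min–max family $(g_s)$ and a definable map $s(r)$ with $|g_{s(r)}-f|<r$ on $Q$ for all $r>0$.

*The valued field.* In an elementary extension, choose $a\in Q$ with coordinates definably independent over $\mathbb R$. Write $\mathbb R\langle\cdot\rangle$ for definable closure, and let $K_0=\mathbb R\langle a\rangle$. Choose $\varepsilon>0$ smaller than all positive elements of $K_0$. Put $k=\mathbb R\langle\varepsilon\rangle$ and $K=\mathbb R\langle a,\varepsilon\rangle$.

Each element of $K$ has the form $\varphi(a,\varepsilon)$ with $\varphi$ definable in $\mathcal R$. Since $(a,\varepsilon)$ is generic, the germ of $\varphi$ there is well defined and $C^2$. Differentiation in the first $m$ variables makes $K$ a real closed $\Delta$-field, with $x=a$. The subfield $K_0$ is a $\Delta$-subfield. Evaluation at $a$ embeds the $\Delta$-field generated by $f$ in $K_0$, because the zero set of a nonzero analytic function has empty interior.

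Let $\mathcal O$ be the convex hull of $K_0$ in $K$. An element $\varphi(a,\varepsilon)$ lies in $\mathcal O$ exactly when $\varphi(a,r)$ has a finite limit as $r\downarrow0$ in $K_0$. Thus $\mathcal O$ is a valuation ring with residue field $K_0$.

*The ring $\mathcal O$ is stable under $\partial_i$.* Otherwise, by genericity of $a$, there are a definable $\varphi$ and an open box of real points $z$ on which $\varphi(z,r)$ has a finite limit, while $|\partial_i\varphi(z,r)|\to\infty$, as $r\downarrow0$. By cell decomposition we may shrink the box so that $\varphi$ is $C^1$, with $\partial_i\varphi$ of constant sign, on its product with some interval $(0,r_0)$. For a segment $[p,q]$ in the box in direction $i$, Fatou's lemma gives
$$|\varphi(q,r)-\varphi(p,r)|=\int_{[p,q]}|\partial_i\varphi(\cdot,r)|\to\infty .$$
This is a contradiction.

*Conclusion.* The element $y=g_{s(\varepsilon)}(a)$ lies in $\mathcal O$ and has residue $f(a)$. For $h$ and $c$ as in Lemma 5.2, the form $d(h(c))-\nabla h(c)\cdot dc$ is a chain-rule form. By that lemma, every linear functional on $\Omega_{K/\mathbb R}$ that kills these forms and the $da_i$ also kills $dy$. So $y$ is implicit.

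By Proposition 3.1, some system $(y;\xi_1,\dots,\xi_N)$ is unobstructed. Rescale the $\xi_j$ to make it integral. By Proposition 4.3, its reduction $(f(a);\bar\xi_1,\dots,\bar\xi_N)$ is unobstructed. This contradicts Proposition 3.2. ∎

## 6. The examples

We use three classical facts. Gauss–Manin systems have regular singularities [De]. For a regular singular system, the Galois group is the Zariski closure of the monodromy group. Bounded holomorphic functions on a connected smooth algebraic curve are constant.

If (H2) fails, normalizing an irreducible horizontal curve gives a connected smooth algebraic curve $W$ with a nonconstant map $W\to S$ along which the monodromy is trivial.

### Proof of Theorem A

Let $P_x(t)=t(1-t^m)\prod(1-x_it)$, and let $S\subset\mathbb A^m$ be the set where $P_x$ has $2m+1$ distinct roots. The curve $v^2=P_x(t)$ has genus $m$. The periods of $t^i\,dt/v$, for $0\le i<2m$, form a fundamental matrix of its Gauss–Manin system on $S$.

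*(H1).* Join $1/x_1$ to the other $2m$ roots by arcs that meet only at $1/x_1$. Their lifts are cycles $\gamma_1,\dots,\gamma_{2m}$ with $\gamma_i\cdot\gamma_j=\pm1$ for $i\ne j$. This intersection matrix is invertible modulo $2$, so the cycles form a basis of the complex homology $H_1$.

Move $1/x_1$ along the $i$-th arc, around its endpoint, and back. By the Picard–Lefschetz formula, the monodromy is, up to sign, the square of the transvection in $\gamma_i$. So $\mathfrak g\subset\mathfrak{sp}(H_1)\cong\operatorname{Sym}^2H_1$ contains each $\gamma_i^2$. For $i\neq j$, the bracket $[\gamma_i^2,\gamma_j^2]$ is a nonzero multiple of $\gamma_i\gamma_j$. Hence $\mathfrak g=\mathfrak{sp}_{2m}$, which is simple.

*(H2).* On a curve $W$ as above, the period map to Siegel space is single-valued. It is constant, since Siegel space is isomorphic to a bounded domain. By Torelli's theorem the fibres over $W$ are isomorphic, so their branch sets are projectively equivalent. Every branch set contains $0,1,\infty$, so only finitely many occur. Thus $W\to S$ is constant, a contradiction.

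Finally, $2\Pi_m=\int_\gamma dt/v$ for the cycle $\gamma$ above $[0,1]$, and $\gamma\ne0$ because $\Pi_m>0$. Some element of $\mathfrak{sp}(H_1)$ sends $\gamma$ to $\gamma$. The corresponding derivation does not kill $\Pi_m$, so $\Pi_m$ is transcendental. Every nonempty open subset of $(-\infty,1)^m$ contains a box in $S$, and Theorem C applies. ∎

### Proof of Corollary B

For (1), the graph of $\Pi_m$ over a compact box is a globally subanalytic subset of $\mathbb R^{m+1}$. For (2), $\Pi_m(x)$ is the area of $\{(t,v):0<t<1,\ v>0,\ v^2P_x(t)<1\}$. In both cases apply Theorem A.

For (3), take a totally real number field of degree $m$, and a torsion-free principal congruence subgroup $\Gamma$ of $SL_2$ over its integers. The Hilbert modular variety $S_0=\Gamma\backslash\mathbb H^m$ is smooth and quasi-projective (Baily–Borel). The first real embedding $\Gamma\hookrightarrow SL_2(\mathbb R)$ defines a flat bundle of rank two. It has a unique algebraic structure with regular singularities [De].

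The monodromy contains a finite-index subgroup of $SL_2(\mathbb Z)$, so $\mathfrak g=\mathfrak{sl}_2$. Since the representation is faithful, a map $W\to S_0$ with trivial monodromy lifts to $\mathbb H^m$ and is constant. This gives (H1) and (H2).

The involution $(z,v)\mapsto(-\bar z,\operatorname{diag}(-1,1)\bar v)$ of $\mathbb H^m\times\mathbb C^2$ normalizes $\Gamma$. Since the algebraic structures are canonical, it defines a real structure on $S_0$ and on the flat bundle. The real points include the Zariski dense image of $(i\mathbb R_{>0})^m$. On a Zariski open subset $S$, choose étale coordinates and a frame defined over $\mathbb R$. Then the matrices $A_i$ are real, analytic and semialgebraic on a small real box $U$.

Take a real solution $(y_1,y_2)$, shrink $U$ so that $y_1\ne0$, and put $f=y_2/y_1$. Some element of $\mathfrak{sl}_2$ sends this solution to an independent one, and so does not kill $f$. Hence $f$ is transcendental. By Theorem C, no o-minimal structure of arity $\le m$ defines $f|_U$.

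On the other hand,
$$\partial_if=(A_i)_{21}+\big((A_i)_{22}-(A_i)_{11}\big)f-(A_i)_{12}f^2 .$$
So the graph of $f$ is a Rolle leaf of a semialgebraic form on $U\times\mathbb R$, and it is definable in the Pfaffian closure of the real field. This holds for every $m$, which proves the first assertion of (3). The second follows because the Pfaffian closure of any o-minimal structure is o-minimal [Sp]. ∎

### Proof of Corollary D

This function solves Picard's regular singular system of rank three on
$$S=\{x_1x_2(1-x_1)(1-x_2)(x_1-x_2)\ne0\}.$$
In the notation of Deligne and Mostow, it has weights $(\frac23,\frac13,\frac13,\frac13,\frac13)$. By Picard's theorem (see [DeM]):

- the monodromy lies in $GL_3(\mathbb Z[e^{2\pi i/3}])$ and projects to a lattice in $PU(2,1)$;
- the ratios of the solutions give a locally biholomorphic map from the universal cover of $S$ to the unit ball in $\mathbb C^2$.

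The determinants of the monodromy are therefore roots of unity, and Borel's density theorem gives $\mathfrak g=\mathfrak{sl}_3$. This is (H1). A curve $W$ as above would map nonconstantly to the ball, so (H2) holds. No nonzero solution is killed by $\mathfrak{sl}_3$, so every branch of the function is transcendental. Now apply Theorem C(a) with $m=2$. ∎
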